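\documentclass[12pt,a4paper,oneside]{amsart}

\usepackage{amsfonts, amsmath, amssymb, amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\inte}{int}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\epsilon}{\varepsilon}

\begin{document}

\title[Symplectic balls and closed billiard trajectories]{Symplectic balls and closed billiard trajectories in asymmetric normed spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend a recent holomorphic construction of symplectic balls to convex bodies with no center of symmetry. We prove that the Gromov width of $K\times K^\circ$ is at least $2+2/s$, where $s\le n$ is the Minkowski asymmetry of $K\subset\mathbb R^n$. This is optimal for every $s$, and it strengthens the known bound $2+2/n$ for the shortest closed billiard trajectory. We also show that all normalized symplectic capacities of a centrally symmetric convex body agree up to a factor of $8$.
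\end{abstract}

\maketitle

\section{Introduction}

This paper deals with lower bounds for the length of closed billiard trajectories in convex bodies. We show that the sharp bounds of this kind for asymmetric norms come from embedded symplectic balls, and so hold for every normalized symplectic capacity.

Let $V$ be an $n$-dimensional real vector space, and let $K\subset V$ and $T\subset V^*$ be convex bodies. Denote by $\xi_T(K)$ the length of the shortest closed billiard trajectory in $K$, for the possibly asymmetric norm with unit ball $T^\circ$. Shiri Artstein-Avidan and Yaron Ostrover~\cite{aao} identified this number with the Hofer--Zehnder capacity $c_{HZ}(K\times T)$. In~\cite{aako} the equality $\xi_{K^\circ}(K)=4$ was proved for $K=-K$ and linked to Mahler's conjecture. For an arbitrary $K$ with the origin in its interior, Akopyan, Balitskiy, Karasev, and Sharipova~\cite{abks} obtained the sharp bound
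\begin{equation}
\label{eq:abks}
\xi_{K^\circ}(K)\ge 2+2/n,
\end{equation}
and its companion $\xi_{(K-K)^\circ}(K)\ge 1+1/n$ was found in~\cite{akp}.

The smallest normalized capacity is the Gromov width $c_G$, which measures the largest embedded ball, and the largest is the cylindrical capacity $c_Z$. They were long expected to coincide on convex bodies. Pazit Haim-Kislev and Yaron Ostrover~\cite{hko} refuted this with a product of two pentagons, for which $c_G<c_{HZ}$. Thus a billiard estimate does not by itself produce a ball. In the symmetric case the ball was recently constructed in a preprint of OpenAI~\cite{oai}: one has $c_G(K\times K^\circ)=4$ for $K=-K$, which implies the symmetric Mahler conjecture. It follows that all capacities of $K\times T$ agree when \emph{both} factors are centrally symmetric~\cite{tz}. Without symmetry, balls of optimal size were known in special products, such as that of a simplex and a permutohedron~\cite{ors}; see also~\cite{bal,rud}.

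We carry the method of~\cite{oai} over to arbitrary convex bodies. Let $s(K)$ be the \emph{Minkowski asymmetry} of $K$, the least $s$ such that $-(K-z)\subseteq s(K-z)$ for some $z$. It is classical that $1\le s(K)\le n$, with $s(K)=n$ precisely for simplices~\cite{gr}. Our main result, Theorem~\ref{thm:main}, is
\[
\xi_{K^\circ}(K)\ \ge\ c_G(K\times K^\circ)\ \ge\ 2+\frac{2}{s(K)}\ \ge\ 2+\frac2n
\]
for every position of the origin inside $K$. It contains both~\eqref{eq:abks} and the lower bound of~\cite{oai}. The function $2+2/s$ cannot be increased at any $s\ge1$, and the value $2+2/n$ occurs only for a simplex with centroid at the origin. We also show that the first inequality of the chain can be strict.

Efim Gluskin and Yaron Ostrover~\cite{go} studied the conjecture that all normalized capacities of a convex body $X\subset\mathbb R^{2n}$ agree up to an absolute constant. For centrally symmetric $X$ they compared $c_{HZ}$ with $c_Z$ (see also~\cite{ak}), but the Gromov width was left open; for it, John's theorem gives the factor $2n$. In Section~\ref{sec:derivation} we settle the centrally symmetric case of the conjecture by proving
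\[
c_Z(X)\le 8\,c_G(X).
\]
We also get the factor $2$ for products $K\times T$ with \emph{one} symmetric factor. For a general convex body we only obtain the stabilized inequality $c_{HZ}(X)\le 4\,c_G(X\times\mathbb R^{2n})$.

\section{The holomorphic approach to ball embeddings}

We equip $V\times V^*\cong\mathbb R^{2n}$ with the form $\omega=\sum dq_i\wedge dp_i$ and write $B^{2n}(a)=\{\pi|z|^2<a\}$. A \emph{normalized capacity} is a function $c$ of an open subset of $\mathbb R^{2n}$ that is monotone under symplectic embeddings, is $2$-homogeneous under dilations, and equals $a$ on $B^{2n}(a)$ and on $B^2(a)\times\mathbb R^{2n-2}$. The capacity of a closed convex set means that of its interior. Capacities are continuous on convex bodies, and $c(tK\times T)=c(K\times tT)=t\,c(K\times T)$ for $t>0$.

We will use the following \emph{rectangle bound}. If two linear functions with Poisson bracket $\pm1$ map $X$ into intervals of lengths $a$ and $b$, then $c_Z(X)\le ab$. Indeed, such functions are, up to sign, a pair of canonical coordinates, and an open rectangle is symplectomorphic to a disk.

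The support function of $T$ is denoted by $h_T$, and the length of a polygonal line is $\ell_T(P)=\sum h_T(q_{i+1}-q_i)$. By~\cite[Theorem~2.1]{abks}, which extends~\cite{bb}, and by~\cite{aao},
\begin{equation}
\label{eq:xi}
\xi_T(K)=\min_P\ell_T(P)=c_{HZ}(K\times T),
\end{equation}
where $P$ runs over the closed polygonal lines that fit into no translate of $\inte K$. For non-smooth bodies the first equality is the definition of $\xi_T(K)$, and the second follows by continuity.

\begin{definition}
For a convex body $T$ with the origin in its interior, the \emph{chord body} of $T$ is the origin-symmetric convex body
\[
C(T)=\conv\{p-p' : p,p'\in\partial T,\ 0\in[p,p']\}.
\]
\end{definition}

\begin{theorem}
\label{thm:chord}
Let $T\subset V^*$ be a convex body with the origin in its interior. Then every normalized capacity of $C(T)^\circ\times T$ equals $2$.
\end{theorem}

\begin{remark}
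If $T=-T$ then $C(T)=2T$, and this is the theorem of~\cite{oai}. We follow the scheme of that paper, which uses high powers of the inverse of a conformal map due to Gross~\cite{gross}. The new ingredient is to give each chord its own conformal map, adapted to the ratio in which the origin divides the chord.
\end{remark}

We need two lemmas. The first is from~\cite[Section~2]{oai}, and we recall its proof for completeness.

\begin{lemma}[OpenAI, 2026]
\label{lem:ball}
Let $\Omega\subset\mathbb C^n$ be an open neighborhood of $0$. Let $f:\Omega\to\mathbb C^m$ be holomorphic, vanish only at $0$, and satisfy $|f(z)|=O(|z|^k)$ there. Put $\rho=|f|^2$ and assume that $\{\rho\le t\}$ is compact for every $t<1$. Then, for $0<a<k$, the ball $B^{2n}(\pi a)$ embeds symplectically into $U=\{\rho<1\}$ with the form $\frac i2\partial\bar\partial(|z|^2+\rho)$.
\end{lemma}

\begin{proof}
Choose $\theta<1$ and $\mu$ with $a<\mu<\theta k$. Take a smooth increasing convex function $\chi$ on $(-\infty,0)$ that has slope $\theta$ near $-\infty$ and equals $e^t$ near $0$. The function $\psi=\chi(\log\rho)$ is smooth and plurisubharmonic on $U\setminus\{0\}$. It equals $\rho$ outside a compact subset of $U$, and $\psi\le\theta k\log|z|^2+O(1)$ near $0$.

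Fix a ball $\{|z|\le R\}\subset U$ and put $v_\delta=\mu\log(|z|^2+\delta)-M$, with $M$ so large that $v_1<\psi-1$ for $|z|=R$. Since $\mu<\theta k$, there is $r<R$ such that $v_0>\psi+1$ for $0<|z|\le r$. For $\delta\in(0,1)$, replace $\psi$ inside $\{|z|\le R\}$ by a regularized maximum of $\psi$ and $v_\delta$, equal to the true maximum where they differ by at least $1$. We get a smooth plurisubharmonic function $\tilde\psi$ on $U$, equal to $v_\delta$ for $|z|\le r$ and to $\rho$ outside a compact set.

The forms $\frac i2\partial\bar\partial\bigl(|z|^2+(1-t)\rho+t\tilde\psi\bigr)$, $t\in[0,1]$, are K\"ahler, and their derivative in $t$ has a compactly supported primitive. By Moser's argument they are all symplectomorphic. For $t=1$ the radial map $z\mapsto z\sqrt{1+\mu/(|z|^2+\delta)}$ identifies $\{|z|<r\}$ with the standard ball of squared radius $r^2+\mu r^2/(r^2+\delta)$. This exceeds $a$ for small $\delta$.
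\end{proof}

\begin{lemma}
\label{lem:lens}
Let $\alpha,\beta>0$ and $\alpha+\beta=1$. There are a bounded convex domain $D\subset\{x+iy:|x|<1\}$ containing $0$ and a conformal map $g$ of $D$ onto the unit disk, with $g(0)=0$, having the following property. For every $\epsilon>0$ and all sufficiently large $k$ there is a smooth function $u:D\to\mathbb R$ with
\[
\partial_yu=\frac{2}{\pi k}\,|(g^k)'|^2,\qquad -\beta|g|^{2k}-\epsilon\le u\le\alpha|g|^{2k}+\epsilon .
\]
\end{lemma}

\begin{proof}
Put $\zeta=e^{2\pi i\alpha}$ and $\kappa=1/(\pi^2\alpha\beta)$, and define on the unit disk
\[
H(w)=\kappa\log\frac{1-w/\zeta}{1-w},\quad H(0)=0,\qquad F(w)=\int_0^w\frac{H(t)}{t}\,dt .
\]
The function $H$ maps the disk conformally onto the strip $-\frac1{\pi\beta}<\Im H<\frac1{\pi\alpha}$. The boundary arc $0<\arg w<2\pi\alpha$ goes to the upper edge of the strip, and the complementary arc to the lower edge. The strip is starlike about $0$, so
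\[
\nu(w):=\Re\frac{wH'(w)}{H(w)}=\Re\Bigl(1+\frac{wF''(w)}{F'(w)}\Bigr)>0,
\]
and $F$ is univalent with convex image (Alexander's theorem, see~\cite[\S2.5]{duren}). Let $D$ be this image and $g=F^{-1}$.

The $j$th Taylor coefficient of $F$ is $O(j^{-2})$, so $F$ is continuous on the closed disk and $D$ is bounded. We have $\partial_\theta\Re F(re^{i\theta})=-\Im H(re^{i\theta})$, which is bounded. Letting $r\to1$, we see that $\Re F(e^{i\theta})$ decreases linearly by $2$ along the first arc and increases linearly by $2$ along the second. Its mean value is $0$. Hence $\Re F(1)=1$, $\Re F(\zeta)=-1$, and $|x|<1$ on $D$.

Write $w=g(x+iy)$ and $\sigma=\Im H(w)$. From $g'=1/F'(w)=w/H(w)$ we get
\begin{equation}
\label{eq:derivatives}
\partial_y\sigma=\nu(w)>0,\qquad \partial_y|g|^{2k}=2k\sigma|g|^{2k-2}|g'|^2 .
\end{equation}
The curve $\{\sigma=0\}$ joins $F(\zeta)$ to $F(1)$, so it meets every vertical chord of $D$. By~\eqref{eq:derivatives} it does so exactly once and transversally. Therefore the formula for $\partial_yu$ in the lemma, together with $u=0$ on $\{\sigma=0\}$, defines a smooth function $u$ on $D$. It satisfies
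\begin{equation}
\label{eq:two-ways}
\partial_yu=\frac{2k|w|^{2k-2}}{\pi E(w)}\,\partial_y\sigma,\qquad \pi\sigma\,\partial_yu=\partial_y|g|^{2k},
\end{equation}
where $E=\nu|F'|^2$ is positive and continuous in the disk, and $|w|^2E=\Re(wH'\overline H)$.

Put $\eta=\epsilon/2$ and consider first the region
\[
W=\Bigl\{w: -\frac1{\pi(\beta+\eta)}\le\Im H(w)\le\frac1{\pi(\alpha+\eta)}\Bigr\}.
\]
It is bounded by two circular arcs from $\zeta$ to $1$, both transversal to the unit circle. So $W$ approaches the circle only at $1$ and $\zeta$, and the ratio $(1-|w|)/|1-w|$ stays away from zero as $w\to1$ in $W$. Near $1$ we have
\[
H=\kappa\log\frac1{|1-w|}+O(1),\qquad wH'=\frac{\kappa}{1-w}+O(1),\qquad \Re\frac1{1-w}\ge\frac{1-|w|}{|1-w|^2}.
\]
Consequently, as $w\to1$ in $W$,
\[
(1-|w|)E(w)\ge\kappa^2\Bigl(\frac{1-|w|}{|1-w|}\Bigr)^2\log\frac1{|1-w|}-O(1)\longrightarrow\infty .
\]
The same holds at $\zeta$, with $w/\zeta$ and $-H$ in place of $w$ and $H$. Since $k|w|^{2k-2}(1-|w|)\le1$, the quotient $k|w|^{2k-2}/E(w)$ is arbitrarily small, uniformly in $k$, near the two ends of $W$. On the remaining compact part of $W$ it tends to zero uniformly as $k\to\infty$. Since $\sigma$ is bounded, the first equality in~\eqref{eq:two-ways} gives $|u|\le\eta$ on $F(W)$ for large $k$.

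On the part of a vertical chord above $F(W)$, the second equality in~\eqref{eq:two-ways} gives $0\le\partial_yu\le(\alpha+\eta)\,\partial_y|g|^{2k}$. Hence there
\[
0\le u\le\eta+(\alpha+\eta)|g|^{2k}\le\alpha|g|^{2k}+\epsilon.
\]
In the same way, $0\ge u\ge-\beta|g|^{2k}-\epsilon$ below $F(W)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:chord}]
We first show that $c_G\ge2$. Identify $V$ and $V^*$ with $\mathbb R^n$ and fix $\delta>0$. Choose chords $[-\beta_jb_j,\alpha_jb_j]$ of $T$, $j=1,\dots,m$, with $\alpha_j,\beta_j>0$ and $\alpha_j+\beta_j=1$, so that
\[
C(T)\subseteq(1+\delta)\conv\{\pm b_1,\dots,\pm b_m\}.
\]
Let $D_j,g_j,u_j$ be given by Lemma~\ref{lem:lens} for $\alpha_j,\beta_j$, a small $\epsilon$, and a common large $k$. The set
\[
\Omega=\{z\in\mathbb C^n:\langle b_j,z\rangle\in D_j\text{ for all }j\},
\]
where the pairing is complex linear, is open, bounded, and independent of $k$. Put $f_j(z)=g_j(\langle b_j,z\rangle)^k$ and $\rho=\sum|f_j|^2$. The map $f=(f_1,\dots,f_m)$ satisfies the assumptions of Lemma~\ref{lem:ball}, because the $b_j$ span $\mathbb R^n$ and the inequality $\rho\le t<1$ confines each $\langle b_j,z\rangle$ to a compact subset of $D_j$. On $U=\{\rho<1\}$ define
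\[
\Psi(z)=\Bigl(x,\ \frac{2}{\pi k}\,y+\sum_ju_j(\langle b_j,z\rangle)\,b_j\Bigr),\qquad z=x+iy.
\]
Then
\begin{align*}
\Psi^*\omega&=\frac2{\pi k}\sum_l dx_l\wedge dy_l+\sum_j(\partial_yu_j)\,d\langle b_j,x\rangle\wedge d\langle b_j,y\rangle\\
&=\frac{2}{\pi k}\cdot\frac i2\partial\bar\partial(|z|^2+\rho).
\end{align*}
Each $u_j$ is nondecreasing along the vertical chords of $D_j$. So the difference of the momenta of $\Psi(x+iy)$ and $\Psi(x+iy')$, paired with $y-y'$, is at least $\frac2{\pi k}|y-y'|^2$. Thus $\Psi$ is an injective local diffeomorphism, and Lemma~\ref{lem:ball} gives $c_G(\Psi(U))\ge\frac2{\pi k}\cdot\pi k=2$.

Let us locate the image. From $|\langle b_j,x\rangle|<1$ we get $x\in(1+\delta)C(T)^\circ$. Each value $u_j(\langle b_j,z\rangle)$ is within $\epsilon$ of $|f_j|^2t_j$ for some $t_j\in[-\beta_j,\alpha_j]$. The sum $\sum|f_j|^2t_jb_j$ lies in $T$, being a convex combination of $0$ and the points $t_jb_j\in T$. So the momentum is within $\epsilon\sum|b_j|+O(1/k)$ of $T$. For small $\epsilon$ and large $k$ we obtain $\Psi(U)\subset(1+\delta)(C(T)^\circ\times T)$, and we let $\delta\to0$.

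Now we show that $c_Z\le2$. Let $\lambda$ be minimal with $-T\subseteq\lambda T$. There is $p\in\partial T$ with $p'=-\lambda p\in T$. If $x\in V$ is an outer normal to $T$ at $p$, the inclusion $-T\subseteq\lambda T$ shows that $\langle\cdot,x\rangle$ attains its minimum on $T$ at $p'$. In particular $p'\in\partial T$ and $b=p-p'\in C(T)$. Scale $x$ so that $\langle b,x\rangle=1$. Then $\langle b,\cdot\rangle$ maps $C(T)^\circ$ into $[-1,1]$, while $\langle\cdot,x\rangle$ maps $T$ onto an interval of length $1$. The rectangle bound completes the proof.
\end{proof}

\section{Derivation of dimension-free estimates}
\label{sec:derivation}

\subsection{Billiards with a symmetric norm}

For $T=-T$ let $w_T(K)=\min_{p\in\partial T}h_{K-K}(p)$ be the minimal width of $K$ in the norm $h_T$.

\begin{theorem}
\label{thm:one-factor}
If $K\subset V$ and $T=-T\subset V^*$ are convex bodies, then
\[
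\Bigl(1+\frac1{s(K)}\Bigr)w_T(K)\le c_G(K\times T)\le c_Z(K\times T)\le2w_T(K).
\]
\end{theorem}

\begin{proof}
Write $s=s(K)$ and $w=w_T(K)$, and translate $K$ so that $-K\subseteq sK$. The origin is then an interior point of $K$. The chord of $K$ through $0$ and $q\in\partial K$ contains $-q/s$, so $C(K)\supseteq(1+1/s)K$. Since $C(K)$ is convex and symmetric, it contains $\frac12(1+1/s)(K-K)$. Therefore
\[
T\supseteq w(K-K)^\circ\supseteq\tfrac w2(1+1/s)\,C(K)^\circ .
\]
The lower bound follows from Theorem~\ref{thm:chord}, with the factors exchanged by $(q,p)\mapsto(-p,q)$. For the upper bound take $b\in\partial T$ with $h_{K-K}(b)=w$ and $x$ with $\langle b,x\rangle=h_T(x)=1$, and apply the rectangle bound to $\langle b,q\rangle$ and $\langle p,x\rangle$.
\end{proof}

\begin{remark}
In particular, $c_G(K\times(K-K)^\circ)\ge1+1/s(K)\ge 1+1/n$, which strengthens the billiard estimate of~\cite{akp}.
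\end{remark}

\subsection{Centrally symmetric bodies}

A symmetric body need not be a product, but we can place a large product in it by a nonlinear shear.

\begin{theorem}
\label{thm:symmetric}
For every centrally symmetric convex body $X\subset\mathbb R^{2n}$ we have $c_Z(X)\le8\,c_G(X)$.
\end{theorem}

\begin{proof}
We may assume that $X=-X$ and, by continuity, that $\partial X$ is smooth and positively curved. Consider the norm $N(y)=\max_{z\in X}\omega(z,y)$ and its unit ball $Y$, so that
\begin{equation}
\label{eq:bipolar}
rX=\{z:\omega(z,y)\le rN(y)\text{ for all }y\}.
\end{equation}
Rescale $X$ so that the maximum of $\omega$ on $Y\times Y$ equals $1$; then $|\omega(z,y)|\le N(z)N(y)$. If the maximum is attained at $(y,y')$, the rectangle bound for $\omega(\cdot,y)$ and $\omega(\cdot,y')$ gives $c_Z(X)\le4$, as in~\cite{go}. It remains to prove that $c_G(X)\ge1/2$.

Let $Q\subset V$ be the projection of $Y\subset V\times V^*$. By~\eqref{eq:bipolar}, $\{0\}\times Q^\circ\subset X$. Define
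\[
G(q,p)=\tfrac12\langle p,q\rangle+\tfrac14N(q,p)^2,\qquad \Phi(q)=\min_pG(q,p).
\]
The function $G$ is $C^1$, and it is strictly convex and coercive in $p$. So the minimizer $z=(q,p)$ is unique and depends continuously on $q$, and $\Phi$ is $C^1$. Since $\partial_pG(z)=0$, we have $d\Phi_q(v)=dG_z(y)$ for every $y=(v,\eta)\in V\times V^*$. We claim that
\begin{equation}
\label{eq:section}
(q,d\Phi_q)\in\tfrac12X\quad\text{for all }q\in\tfrac14Q .
\end{equation}
For $q=0$ we have $z=0$ and $d\Phi_0=0$. So let $q\ne0$ and $r=N(z)>0$. Then
\[
d\Phi_q(v)=\tfrac12\langle p,v\rangle+\tfrac12\langle\eta,q\rangle+\tfrac r2\,dN_z(y),
\]
and hence
\begin{equation}
\label{eq:key}
\omega\bigl((q,d\Phi_q),y\bigr)=\langle\eta,q\rangle-d\Phi_q(v)=\tfrac12\omega(z,y)-\tfrac r2\,dN_z(y).
\end{equation}
As $|dN_z(y)|\le N(y)$, the right hand side is at most $rN(y)$. Thus $(q,d\Phi_q)\in rX$.

To estimate $r$, take $z_0=(q,p_0)$ with $N(z_0)\le1/4$ and substitute $y=z-z_0$ into~\eqref{eq:key}. This vector has $v=0$, so the left hand side equals $\omega(z,y)$. Therefore $r\,dN_z(z-z_0)=-\omega(z,y)=\omega(z,z_0)$, and
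\[
r\bigl(r-\tfrac14\bigr)\le r\,dN_z(z-z_0)=\omega(z,z_0)\le\tfrac r4 .
\]
So $r\le1/2$, which proves~\eqref{eq:section}.

It follows that the shear $(q,p)\mapsto(q,p+d\Phi_q)$ takes $\frac14Q\times\frac12Q^\circ$ into $\frac12X+\frac12X=X$. Replacing $\Phi$ by a smooth $C^1$-close function, we get a symplectic embedding of this product into $(1+\delta)X$ for any $\delta>0$. By the symmetric case of Theorem~\ref{thm:chord}, its Gromov width is $4\cdot\frac14\cdot\frac12=\frac12$.
\end{proof}

\subsection{Arbitrary convex bodies}

Let $J$ be the standard complex structure on $\mathbb R^{2n}$ and let $\lambda=\frac12\langle Jq,dq\rangle$, $q\in\mathbb R^{2n}$. We use Clarke's dual action principle~\cite{clarke} in the following form (see also~\cite{ak}). For a convex body $X\subset\mathbb R^{2n}$ with $0\in\inte X$,
\begin{equation}
\label{eq:clarke}
c_{HZ}(X)=\inf_P\frac{\ell_X(P)^2}{4\left|\int_P\lambda\right|},
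\end{equation}
the infimum being over closed polygonal lines with $\int_P\lambda\neq0$. The sign of the integral is immaterial, since listing the edge vectors in reverse order changes the sign and keeps the length.

\begin{theorem}
\label{thm:stable}
For every convex body $X\subset\mathbb R^{2n}$ we have $c_{HZ}(X)\le4\,c_G(X\times\mathbb R^{2n})$, where the product is symplectic.
\end{theorem}

\begin{proof}
Assume that $0\in\inte X$ and $c_{HZ}(X)=1$. We work in the cotangent bundle of $\mathbb R^{2n}$, with coordinates $q,p\in\mathbb R^{2n}$. The components of $p-\frac12Jq$ have the same Poisson brackets as the standard coordinates of $\mathbb R^{2n}$. Hence
\[
\widetilde X=\{(q,p):p-\tfrac12Jq\in X\}
\]
is linearly symplectomorphic to $X\times\mathbb R^{2n}$.

Put $S=\frac14C(X)^\circ$. Since $\pm X\subseteq C(X)$, we have $h_X(\pm q)\le1/4$ on $S$. Imitating the Ma\~n\'e potential of Lagrangian dynamics, define
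\[
\Phi(q)=\inf_P\Bigl(\tfrac12\ell_X(P)+\int_P\lambda\Bigr),
\]
where $P$ runs over the polygonal paths in $S$ from $0$ to $q$. A path in $S$ of length at most $1/2$ can be closed up through the origin by two radial segments, on which $\lambda$ vanishes. The resulting loop has length at most $1$, so by~\eqref{eq:clarke} the integral of $\lambda$ over the path is at least $-1/4$. Cutting any $P$ into pieces of length $1/2$ and one shorter piece, we find that $\Phi\ge-1/4$.

So $\Phi$ is finite, and its definition gives
\[
\Phi(q+v)-\Phi(q)\le\tfrac12h_X(v)+\tfrac12\langle Jq,v\rangle\qquad\text{for }q,\,q+v\in S .
\]
In particular $\Phi$ is Lipschitz. The right hand side is affine in $q$, so convolution with a narrow even mollifier preserves this inequality on $(1-\delta)S$. After this smoothing, $\nabla\Phi(q)-\frac12Jq\in\frac12X$ in the interior of $(1-\delta)S$. The shear $(q,p)\mapsto(q,p+\nabla\Phi(q))$ then embeds the interior of $(1-\delta)S\times\frac12X$ into $\widetilde X$. By Theorem~\ref{thm:chord} this product has Gromov width $(1-\delta)/4$.
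\end{proof}

\begin{remark}
We do not claim that the constants $8$ and $4$ are optimal. We have not been able to remove the factor $\mathbb R^{2n}$ from Theorem~\ref{thm:stable}, and the conjecture studied in~\cite{go} is not settled here for non-symmetric bodies.
\end{remark}

\section{The sharp bound for non-symmetric polar products}

We return to $K\times K^\circ$. In view of Theorem~\ref{thm:chord}, the task is to inscribe in $K$ a large homothet of $C(K^\circ)^\circ$. We will center it at a suitable point between the origin and the Minkowski center of $K$.

\begin{theorem}
\label{thm:main}
Let $K\subset\mathbb R^n$ be a convex body with the origin in its interior. Then
\[
\xi_{K^\circ}(K)\ge c_G(K\times K^\circ)\ge2+\frac2{s(K)}\ge2+\frac2n .
\]
Moreover, each of the two quantities $\xi_{K^\circ}(K)$ and $c_G(K\times K^\circ)$ has the following properties.
\begin{enumerate}
\item[(a)] It equals $2/(1-\sum m_i^2)$ if $K$ is a simplex in which the origin has barycentric coordinates $m_0,\dots,m_n$.
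\item[(b)] It equals $2+2/n$ if and only if $K$ is a simplex with centroid at the origin.
\item[(c)] For every real $s\ge1$, its infimum over the bodies of all dimensions with $s(K)=s$ is $2+2/s$. The infimum is attained when $s$ is rational.
\end{enumerate}
\end{theorem}

\begin{proof}
The first inequality follows from~\eqref{eq:xi} and the last from $s(K)\le n$. Put $S=C(K^\circ)^\circ$. By Theorem~\ref{thm:chord},
\begin{equation}
\label{eq:inscribe}
c_G(K\times K^\circ)\ge2t\quad\text{whenever $K$ contains a translate of $tS$.}
\end{equation}
For a nonzero $b\in V^*$ write $a_\pm=h_K(\pm b)$. The chord of $K^\circ$ through the origin in the direction $b$ is $[-b/a_-,\,b/a_+]$. Hence $(1/a_++1/a_-)\,b\in C(K^\circ)$, that is,
\begin{equation}
\label{eq:harmonic}
h_S(b)\le\frac{a_+a_-}{a_++a_-}.
\end{equation}

Let $s=s(K)$ and choose $z$ with $-(K-z)\subseteq s(K-z)$. In terms of support functions,
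\[
a_-\le sa_+-(s+1)\langle b,z\rangle .
\]
We also have
\[
(s^2a_++a_-)(a_++a_-)-(s+1)^2a_+a_-=(sa_+-a_-)^2\ge0 .
\]
Combining these two inequalities with~\eqref{eq:harmonic}, we get
\[
h_S(b)\le\frac{s^2a_++a_-}{(s+1)^2}\le\frac{s}{s+1}\Bigl(h_K(b)-\Bigl\langle b,\frac zs\Bigr\rangle\Bigr).
\]
This holds for all $b$, so $z/s+(1+1/s)S\subseteq K$. Now~\eqref{eq:inscribe} gives $c_G(K\times K^\circ)\ge2+2/s$.

We turn to (a). Let $v_0,\dots,v_n$ be the vertices of $K$ and let $\lambda_i(x)=m_i+\langle b_i,x\rangle$ be the barycentric coordinates. Then $\sum b_i=0$, $h_K(b_i)=1-m_i$, and $h_K(-b_i)=m_i$. By~\eqref{eq:harmonic} and the symmetry of $S$, we have $|\langle b_i,x\rangle|\le m_i(1-m_i)$ on $S$. Put
\[
\Sigma=\sum_im_i(1-m_i)=1-\sum_im_i^2=2\sum_{j<i}m_im_j,
\]
and let $x_0$ be the point with barycentric coordinates $m_i(1-m_i)/\Sigma$. All the $\lambda_i$ are nonnegative on $x_0+S/\Sigma$, so $c_G(K\times K^\circ)\ge2/\Sigma$ by~\eqref{eq:inscribe}.

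For the opposite bound we use the trajectory found in~\cite{abks}. Up to translation its vertices are $q_i=\frac2\Sigma\sum_{j<i}m_jv_j$, $i=0,\dots,n$. Since $\sum m_jv_j=0$, its edges are $\frac2\Sigma m_iv_i$ and its length is $2/\Sigma$. Since $\langle b_i,v_j\rangle=-m_i$ for $j\ne i$, for every translation vector $t$ we have
\[
\sum_i\lambda_i(q_i+t)=1-\frac2\Sigma\sum_{j<i}m_im_j=0 .
\]
So no translate of this line lies in $\inte K$, and $\xi_{K^\circ}(K)\le2/\Sigma$. This proves (a).

If one of the two quantities equals $2+2/n$, then $s(K)=n$ and $K$ is a simplex. Thus (b) follows from (a), because $\sum m_i^2\ge\frac1{n+1}$ with equality exactly when all the $m_i$ coincide.

To prove (c), let first $s=(m-k)/k$ with integers $m\ge2k\ge2$. In the hyperplane $V=\{x\in\mathbb R^m:\sum x_i=0\}$ consider the hypersimplex
\[
K=\{x\in V:-1\le x_i\le s\text{ for all }i\}.
\]
We have $-K\subseteq sK$, so $s(K)\le s$. Let $v_1,\dots,v_m\in\partial K$ be the successive cyclic shifts of the vector $(s,\dots,s,-1,\dots,-1)$ with $k$ entries equal to $s$. They sum to zero. The closed line $P$ with successive edges $\frac2{m-k}v_j$ has length $\frac{2m}{m-k}=2+2/s$.

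When $P$ is traversed with unit speed, each coordinate alternately rises linearly by $2$ and falls linearly by $2$. Translate $P$ in $V$ so that its time average is $0$; then each coordinate ranges over $[-1,1]$. Every $t\in V$ has a coordinate $t_i\le0$, so $P+t$ contains a point with $x_i\le-1$ and does not lie in $\inte K$. Hence
\[
2+2/s\ge\xi_{K^\circ}(K)\ge c_G(K\times K^\circ)\ge2+2/s(K)\ge2+2/s,
\]
and equality holds throughout.

For an irrational $s$, take the hypersimplex $K'$ of a rational $s'\in[1,s)$ and any body $K''$ with $0\in\inte K''$ and $s(K'')=s$. The latter exists in any dimension exceeding $s$, by continuity of the asymmetry. The Cartesian product $K=K'\times K''$ has $s(K)=s$, and the line $P\times\{0\}$ shows that $\xi_{K^\circ}(K)\le2+2/s'$. It remains to let $s'\to s$.
\end{proof}

\begin{remark}
Multiplying the hypersimplices by cubes, we see that in a fixed dimension $n$ the bound $2+2/s$ is attained for all $s=m/k-1$ with $2k\le m\le n+1$, in particular for $s=1,2,\dots,n$. For other values of $s$ we do not determine the minimum in a fixed dimension.
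\end{remark}

The Gromov width of $K\times K^\circ$ equals the billiard length both for origin-symmetric bodies and for simplices. One may ask whether this is so for every $K$. The answer is negative, because the example of~\cite{hko} can be built into a polar product.

\begin{theorem}
\label{thm:gap}
In every sufficiently large odd dimension $n$ there is a convex body $K$ with the origin in its interior such that
\[
\xi_{K^\circ}(K)>\bigl(n!\,\vol K\cdot\vol K^\circ\bigr)^{1/n}\ge c_G(K\times K^\circ).
\]
\end{theorem}

\begin{proof}
The second inequality always holds, since symplectic embeddings preserve volume. Let $\Pi$ be a regular pentagon inscribed in the unit circle, let $\Pi'$ be its rotation by $\pi/2$, and put $\xi_0=c_{HZ}(\Pi\times\Pi')$. The rectangle bound gives $\xi_0\le4$, and the result of~\cite{hko} is
\[
\gamma:=\frac{\xi_0^2}{2\vol\Pi\cdot\vol\Pi'}=\frac{3+\sqrt5}{5}>1 .
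\]
Let $n=2m+1$. Let $A=\Pi^m\subset\mathbb R^{2m}$, and let $A'$ be the convex hull of $m$ copies of $\Pi'$ placed in the corresponding coordinate planes. Then $\vol A'=(2\vol\Pi')^m/(2m)!$, and $\langle p,q\rangle\le1$ for $p\in A'$, $q\in A$.

A closed line that fits into no translate of the interior of $A\times[-1,1]$ has a projection with the same property with respect to one of the $m+1$ factors. The support function of $A'\times[-1,1]$ dominates that of $\Pi'$ on each planar projection, and that of $[-1,1]$ on the last one. So by~\eqref{eq:xi} and translation invariance, the bodies
\[
K_0=A\times[1,3],\qquad T_0=A'\times[-3,-1]
\]
satisfy $c_{HZ}(K_0\times T_0)\ge\min(\xi_0,4)=\xi_0$. Note that $\langle p,q\rangle\le0$ for $p\in T_0$, $q\in K_0$.

Put $W=A\times[-3,3]$ and, for $\delta>0$,
\[
K=\{q\in W:\langle p,q\rangle\le\delta\text{ for all }p\in T_0\}.
\]
Then $0\in\inte K$, $K_0\subseteq K\subseteq W$, and $\delta K^\circ=\conv(T_0\cup\delta W^\circ)$. For small $\delta$ we have $T_0\subseteq\delta K^\circ\subseteq A'\times[-3,3]$. Therefore
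\[
\frac{\xi_{K^\circ}(K)^n}{n!\,\vol K\cdot\vol K^\circ}
=\frac{c_{HZ}(K\times\delta K^\circ)^n}{n!\,\vol(K\times\delta K^\circ)}
\ge\frac{\xi_0^{2m+1}}{36\,n!\,\vol A\cdot\vol A'}
=\frac{\xi_0\,\gamma^m}{36(2m+1)},
\]
which exceeds $1$ for large $m$.
\end{proof}

\end{document}
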